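\documentclass[reqno,12pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,enumitem,hyperref,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cit}[theorem]{Citation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ftwo}{\mathbb{F}_2}
\newcommand{\Mo}{\mathfrak{M}}
\newcommand{\types}{\mathcal{L}}
\newcommand{\bi}{\mathbf{i}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\id}{id}
\numberwithin{equation}{section}

\begin{document}

\title[Finitely presented residually finite amenable groups]{Embedding bounded self-similar groups into\\ finitely presented residually finite amenable groups}
\author{Claude}
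\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every group generated by a finite bounded automaton, for instance the Grigorchuk group or the Basilica group, embeds in a finitely presented group that is both residually finite and amenable. In particular, there is a finitely presented residually finite amenable group that is not elementary amenable. The overgroup is the first term of a sequence of finitely presented groups, each an iterated wreath product built from the next. The sequence comes from Kleene's recursion theorem, and amenability comes from F\o lner sets found at a sparse sequence of scales.
\end{abstract}

\maketitle
\thispagestyle{empty}

\section{Introduction}

A problem going back to Day \cite{day57} asks how far the amenable groups extend beyond the elementary ones. Recall that a group is \emph{elementary amenable} if it can be built from finite and abelian groups by taking subgroups, quotients, extensions and directed unions. The first examples separating the two classes were self-similar: the Grigorchuk group \cite{grig80,grig84}, and later the Basilica group \cite{gz02,bv05}. Both are generated by bounded automata, and Bartholdi, Kaimanovich and Nekrashevych proved that all such groups are amenable \cite{bkn10}. These groups act faithfully on locally finite rooted trees, so they are also \emph{residually finite}, meaning that every non-trivial element survives in a finite quotient. The best known ones, however, are not finitely presented.

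The known ways of making them finitely presented come at a price. Zaremsky \cite{zar24} embeds every finitely presented self-similar group in a finitely presented simple group, and contracting groups can be treated similarly \cite{bm}. The full Boone--Higman conjecture has since been proved \cite{oai_bh}. But the R\"over--Nekrashevych groups used in \cite{zar24} are neither amenable nor residually finite. Grigorchuk \cite{grig98} embedded his group in a finitely presented ascending HNN extension, which solved Day's problem for finitely presented groups. This keeps amenability, but Sapir and Wise \cite{sw02} showed that it loses residual finiteness. Passing to covers does not help either, since every finitely presented group surjecting onto the Grigorchuk group or the Basilica group has non-abelian free subgroups \cite{bgh13}. Our main result is that both properties can be kept:

\begin{theorem}\label{thrm:main}
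Every finitely generated group of bounded automatic tree automorphisms embeds in a finitely presented, residually finite, amenable group.
\end{theorem}

See Definition~\ref{def:bounded} for the terminology. The class in question includes the Gupta--Sidki groups and the iterated monodromy groups of all post-critically finite polynomials. As an application, we solve Day's problem for groups that are finitely presented and residually finite at once:

\begin{theorem}\label{thrm:day}
There is a finitely presented, residually finite, amenable group that is not elementary amenable. It can be chosen to contain an infinite finitely generated torsion group of intermediate growth, and not to be subexponentially amenable.
\end{theorem}

We know of no earlier example of a finitely presented, residually finite, amenable group that is not elementary amenable. The finitely presented non-elementary amenable groups surveyed in \cite{bgh13} are ascending HNN extensions of self-similar groups, and the recent example in \cite{oai_amenable} is simple.

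\medskip

Here is the idea. We construct finitely presented groups $G_0,G_1,\dots$ with
\[
G_n\cong W\wr_{\Omega_n}G_n' \quad\text{and}\quad G_n'\cong (A_n\times D)\wr_{V_n}G_{n+1}.
\]
Here the acting groups are on the left, the $\Omega_n$, $V_n$ and $A_n$ are finite, and $W$ and $D$ are fixed virtually nilpotent groups. We present $G_n'$ with its generators spread so far apart that any $t_n$ of them generate an amenable group, for a large number $t_n$. We then present $G_n$ with very few generators, by packing many generators of $G_n'$ into the coordinates of a single element. This presentation is far shorter than the one it encodes, which allows a single finite presentation to encode the entire sequence. Polynomial growth of $W$ gives F\o lner sets that see fewer than $t_n$ generators of $G_n'$ from any one coordinate. If $t_n$ grows quickly enough, these yield F\o lner sets for $G_0$.

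Several ingredients have precedents. Our use of the recursion theorem is modeled on the fixed-point tile sets of Durand, Romashchenko and Shen \cite{drs12}. Packing generators and relations into the coordinates of a direct power is in the spirit of \cite{bm88} and \cite{gkkl08}. Lemma~\ref{lem:wreath} is a form of the standard presentation of a permutational wreath product \cite{cornulier06}. Controlling an infinitely presented group at sparse scales is a familiar technique, see for example \cite{kp13}. The point here is that it can be done inside a finite presentation.

\medskip

The paper has the following structure. Section~\ref{sec:ss} contains background on wreath products and bounded self-similar groups. Section~\ref{sec:systems} sets up the kind of presentation we use, and Section~\ref{sec:two} constructs the two presentations of wreath products. We prove Theorem~\ref{thrm:main} in Section~\ref{sec:proof}. In Section~\ref{sec:examples} we discuss examples and deduce Theorem~\ref{thrm:day}.

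\section{Wreath products and self-similar groups}\label{sec:ss}

Let a group $A$ act on a finite set $\Omega$, not necessarily faithfully. Following \cite{zar24}, we write $A\wr_\Omega G$ for $A\ltimes G^\Omega$. We write elements as $g=\bar g\,(g_\omega)_{\omega\in\Omega}$ with $\bar g\in A$, and call the $g_\omega$ the \emph{states} of $g$. Thus $(gh)_\omega=g_{\bar h\omega}h_\omega$. For $x\in G$, the element of $G^\Omega$ equal to $x$ at $\omega$ and trivial elsewhere is denoted $x^{(\omega)}$, so $ax^{(\omega)}a^{-1}=x^{(a\omega)}$.

Let $N(G)$ be the intersection of the finite index subgroups of $G$.

\begin{lemma}\label{lem:residual}
If $A$ is residually finite and $g\in N(A\wr_\Omega G)$, then $\bar g=1$ and every state of $g$ lies in $N(G)$.
\end{lemma}

\begin{proof}
Let $A_0$ be the kernel of the action on $\Omega$. The group $A\wr_\Omega (G/N(G))$ contains $A_0\times (G/N(G))^\Omega$ with finite index, so it is residually finite.
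\end{proof}

For a finite subset $\Sigma$ of a group, set
\[
\varphi(\Sigma)=\inf_{E}\ \max_{g\in\Sigma}\frac{|gE\setminus E|}{|E|},
\]
where $E$ ranges over the finite non-empty subsets of the group. By F\o lner's criterion, a group with finite generating set $\Sigma$ is amenable if and only if $\varphi(\Sigma)=0$.

\begin{lemma}\label{lem:folner}
Let $A$ be amenable and let $\Sigma\subseteq A\wr_\Omega G$ be finite.
\begin{enumerate}
\item If every element of $\Sigma$ has at most $a$ non-trivial states, all lying in a finite set $\Sigma'\subseteq G$, then $\varphi(\Sigma)\le a\,\varphi(\Sigma')$.
\item Let $E\subseteq A$ be finite and non-empty, with $|\bar gE\setminus E|\le\varepsilon|E|$ for all $g\in\Sigma$. Suppose that for each $\omega$ the set $\{g_{w\omega}\mid g\in\Sigma,\ w\in E\}$ generates an amenable group. Then $\varphi(\Sigma)\le\varepsilon$.
\end{enumerate}
\end{lemma}

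\begin{proof}
Given finite non-empty sets $E\subseteq A$ and $E_\omega\subseteq G$, let $\mathcal E$ be the set of all $w(f_\omega)_\omega$ with $w\in E$ and $f_\omega\in E_\omega$. Since $g\cdot w(f_\omega)_\omega=\bar gw\,(g_{w\omega}f_\omega)_\omega$, we have
\[
\frac{|g\mathcal E\setminus\mathcal E|}{|\mathcal E|}\le \frac{|\bar gE\setminus E|}{|E|}+\max_{w\in E}\sum_{\omega\in\Omega}\frac{|g_{w\omega}E_\omega\setminus E_\omega|}{|E_\omega|}.
\]
For (1), make the first term arbitrarily small, and let all the $E_\omega$ be one set that nearly attains $\varphi(\Sigma')$. For (2), choose each $E_\omega$ in the given amenable group so as to make the second term arbitrarily small.
\end{proof}

Let $X$ be a finite alphabet and $X^*$ the rooted tree of finite words. An automorphism of $X^*$ permutes $X$ and has a state at each $x\in X$, which is again an automorphism of $X^*$. Iterating gives a state at every vertex.

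\begin{definition}[Bounded automatic]\label{def:bounded}
An automorphism of $X^*$ is \emph{automatic} if it has finitely many distinct states. It is \emph{bounded} if the number of vertices in $X^n$ with non-trivial state is bounded independently of $n$.
\end{definition}

Fix $o\in X$. The \emph{mother group} $\Mo(X)$ is generated by two finite groups. The first is $\Sym(X)$, acting with trivial states. The second is $\Sym(X\setminus\{o\})\wr_{X\setminus\{o\}}\Sym(X)$, where $f=\beta(b_x)_{x\ne o}$ permutes $X$ by $\beta$, and has state $f$ at $o$ and state $b_x$ at $x\ne o$.

\begin{cit}\cite[Theorems~1.2 and~3.3]{bkn10}\label{cit:bkn}
The bounded automatic automorphisms of $X^*$ form an amenable group. Each of its finitely generated subgroups embeds in $\Sym(X')\wr_{X'}\Mo(X')$, where $X'=X^n$ for some $n$.
\end{cit}

We need a version with linear groups in place of symmetric groups. Fix $d\ge6$ for the rest of the paper. Let $Y=\Ftwo^d\setminus\{0\}$ and let $o\in Y$ be the first basis vector. Let $B=\SL_d(\Ftwo)$, let $B_0\le B$ be the copy of $\SL_{d-1}(\Ftwo)$ on the last $d-1$ coordinates, and set $F=B_0\wr_{Y\setminus\{o\}}B$. Define a wreath recursion
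\[
\psi\colon B*F\to B\wr_Y(B*F)
\]
as follows. An element $b\in B$ maps to $b$, with trivial states. An element $f=\beta(b_y)_{y\ne o}\in F$ maps to $\beta$, with state $f$ at $o$ and state $b_y$ at $y\ne o$. Write $\psi(w)=\bar w(w_y)_{y\in Y}$. Iterating $\psi$ gives an action of $B*F$ on $Y^*$. Let $K$ be its kernel and let $\Mo_d=(B*F)/K$.

\begin{proposition}\label{prop:mother}
\begin{enumerate}
\item The group $\Mo_d$ is amenable.
\item If $|X|\le d$ then $\Sym(X)\wr_X\Mo(X)$ embeds in $B\wr_Y\Mo_d$.
\item If $w\in K$, then all iterated states of $w$ at some level are trivial in $B*F$.
\end{enumerate}
\end{proposition}

\begin{proof}
The elements of $B$ and $F$ act as bounded automatic automorphisms, so (1) follows from Citation~\ref{cit:bkn}.

For (2), identify $X$ with a set of basis vectors containing $o$. Using permutation matrices, and trivial states at the points of $Y\setminus X$, the two groups generating $\Mo(X)$ become subgroups of $B$ and $F$. The subgroup of $\Mo_d$ that they generate acts on $X^*$ as $\Mo(X)$. It acts faithfully there, because a permutation matrix is determined by its action on basis vectors, and all states at points of $Y\setminus X$ are trivial. This proves (2).

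For (3), suppose $w$ has syllable length $\lambda$. Only the syllables from $F$ contribute to a state $w_y$, and each contributes an element of $B$ or $F$. So $w_y$ has syllable length at most $\lceil\lambda/2\rceil$, and all sufficiently deep states of $w$ lie in $B\cup F$. Both $B$ and $F$ act faithfully on $Y^*$.
\end{proof}

\section{Systems of relations}\label{sec:systems}

A group is \emph{superperfect} if its first and second integral homology groups vanish. Every central extension of a superperfect group splits, so it has no non-trivial perfect central extension. The class of superperfect groups is closed under free products and extensions.

\begin{cit}\cite[Sections~5 and~9]{milnor71}\label{cit:steinberg}
For $r\ge5$, the group $\SL_r(\Ftwo)$ is superperfect and is presented by the Steinberg relations among its elementary matrices.
\end{cit}

Throughout, $S$ denotes the simple group $\SL_5(\Ftwo)$. Our presentations will use copies of $S$ as generators. For a set $\alpha$ of five coordinates, let $Q_\alpha\colon S\to\SL_r(\Ftwo)$ be the embedding onto those coordinates. For a subset $b$ of a finite set $Z$, let $\delta_b\colon S\to S^Z$ be the diagonal map into $S^b$. We identify subsets with Boolean functions. We have $[\delta_b(s),\delta_{b'}(s')]=\delta_{b\cap b'}([s,s'])$ and $S$ is perfect. Hence a subgroup containing the images of $\delta_b$ and $\delta_{b'}$ also contains those of $\delta_{b\cap b'}$, $\delta_{b\setminus b'}$ and $\delta_{b\cup b'}$. In particular any family of the $\delta_b$ generates a direct power of $S$, which is all of $S^Z$ if the sets $b$ cover $Z$ and separate its points.

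We also need one infinite group. Let $S$ act $2$-transitively on $31$ points, and let $\Lambda\cong\Z^{30}$ be the sublattice of $\Z^{31}$ with coordinate sum zero. In the coinvariants of $\Lambda$, all the vectors $e_i-e_j$ have the same image $u$, and $u+u=u$. So the coinvariants vanish, and $S\ltimes\Lambda$ is generated by finitely many conjugates of $S$. Let $W_0$ be its universal central extension. This is a superperfect, finitely generated, virtually nilpotent group. The chosen conjugates of $S$ lift to $W_0$, and the lifts generate $W_0$ because it is perfect. For each $q$, the group $W_0$ acts transitively on $\Lambda/2^q\Lambda$ by affine maps.

\begin{definition}[Type]
A \emph{type} $\tau$ of \emph{arity} $j$ is a finitely presented superperfect group $T_\tau$, together with homomorphisms $\phi_1,\dots,\phi_j\colon S\to T_\tau$, called \emph{marks}, whose images generate $T_\tau$. A tuple of homomorphisms $f_1,\dots,f_j\colon S\to H$ \emph{has type} $\tau$ if there is a homomorphism $\theta\colon T_\tau\to H$ with $f_p=\theta\phi_p$ for all $p$. We call $\theta$ the \emph{induced} homomorphism.
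\end{definition}

\begin{lemma}\label{lem:central}
Suppose the images of $f_1,\dots,f_j$ generate $H$, and the tuple has type $\tau$ modulo the center $Z(H)$. Then it has type $\tau$.
\end{lemma}

\begin{proof}
Since $T_\tau$ is superperfect, the homomorphism $T_\tau\to H/Z(H)$ lifts to some $\theta\colon T_\tau\to H$. Now $\theta\phi_p$ and $f_p$ differ by a homomorphism $S\to Z(H)$, which must be trivial.
\end{proof}

Let $\types_0$ be the following finite list of types.
\begin{enumerate}[label=(T\arabic*)]
\item The \emph{Boolean types}: at most four maps $\delta_b$, marking the direct power of $S$ that they generate. These can express that a copy of $S$ is trivial, that two copies are equal, that two copies commute, or that one is the pointwise product of two commuting copies.
\item The group $\SL_6(\Ftwo)$, marked by its six maps $Q_\alpha$.
\item The group $\SL_6(\Ftwo)\wr_{\Ftwo^6\setminus\{0\}}S$, marked by the six $Q_\alpha$ and by any two coordinate copies of $S$, possibly equal.
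\item For each $g\in S$, the group $S\wr_{\mathcal Y}S$, where $\mathcal Y$ is the set of non-empty subsets of $S$ under left translation. The marks are the acting copy of $S$, $\delta_{\mathcal Y_1}$ and $\delta_{\mathcal Y_g}$, where $\mathcal Y_h=\{y\in\mathcal Y\mid h\in y\}$. Note that $g$ conjugates $\delta_{\mathcal Y_1}$ to $\delta_{\mathcal Y_g}$.
\item The group $W_0$, marked by the lifts chosen above.
\item The group $B$, marked by its maps $Q_\alpha$. Also the group $F$, marked by the $Q_\alpha$ in $B_0$ and the $Q_\alpha$ in each coordinate copy of $B$.
\end{enumerate}
For $\tau\in\types_0$ with marks $\phi_p$, let $\tau^+$ be the type $T_\tau\times S$ with marks $(\phi_1,\id),\dots,(\phi_j,\id)$ and $(1,\id)$. Let $*$ be the type $B*F$, with the marks of $B$ and of $F$. Set
\[
\types=\types_0\sqcup\{\tau^+\mid\tau\in\types_0\}\sqcup\{*\},\qquad D=S\times\prod_{\tau\in\types\setminus\{*\}}T_\tau,\qquad W=W_0^k,
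\]
where $k$ is the largest arity in $\types$. The groups $D$ and $W$ are finitely generated and virtually nilpotent, hence amenable and residually finite.

\begin{definition}[System]
A \emph{system} $P$ is a finite set $I$, together with a set of tuples from $I$ of the appropriate length for each $\tau\in\types$, called the \emph{$\tau$-tuples}. The group $G(P)$ is the universal group with homomorphisms $S_i\colon S\to G(P)$, for $i\in I$, such that $(S_{i_1},\dots,S_{i_j})$ has type $\tau$ for every $\tau$-tuple $(i_1,\dots,i_j)$.

We call the $S_i$, and also their images, the \emph{generators} of $P$, and write $\Sigma(P)$ for the union of the images. A \emph{cell} of $P$ is a singleton of $I$ or the set of entries of one of the tuples. The corresponding generators generate a \emph{cell group}.
\end{definition}

Clearly $G(P)$ is finitely presented and generated by the finite set $\Sigma(P)$. If $P$ has exactly one $*$-tuple, we write $\pi_P\colon B*F\to G(P)$ for the induced homomorphism.

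\begin{lemma}[Wreath products]\label{lem:wreath}
Let $P$ be a system on $I$, and let $A$ act transitively on a finite set $\Omega$ with $|\Omega|\ge2$. Let $U_i\subseteq\Omega$ for $i\in I$. Suppose we have homomorphisms $A\to H$ and $f_{i,\omega}\colon S\to H$, for $i\in I$ and $\omega\in U_i$, such that the following hold.
\begin{enumerate}
\item Each $U_i$ has a point $\omega_i$ whose stabilizer centralizes $f_{i,\omega_i}(S)$. Moreover, for each $\omega\in U_i$ there is $a\in A$ with $a\omega_i=\omega$ and $af_{i,\omega_i}a^{-1}=f_{i,\omega}$.
\item For all $i,j\in I$, every pair of distinct points of $\Omega$ can be moved into $U_i\times U_j$ by $A$. The images of $f_{i,\omega}$ and $f_{j,\omega'}$ commute whenever $\omega\ne\omega'$.
\item For each $\tau$-tuple $(i_1,\dots,i_j)$ there is $\omega\in\bigcap_pU_{i_p}$ such that $(f_{i_p,\omega})_p$ has type $\tau$.
\end{enumerate}
Then there is a homomorphism $A\wr_\Omega G(P)\to H$ that extends $A\to H$ and sends $S_i^{(\omega)}$ to $f_{i,\omega}$ for $\omega\in U_i$.
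\end{lemma}

\begin{proof}
By (1), the formula $f_{i,a\omega_i}=af_{i,\omega_i}a^{-1}$ extends the given family to a well defined $A$-equivariant family indexed by all of $I\times\Omega$. By (3) and transitivity, for each $\omega$ the $f_{i,\omega}$ define a homomorphism $G(P)\to H$. By (2), these homomorphisms have commuting images for different $\omega$.
\end{proof}

The next lemma presents an exponentially large power of $S$ with polynomially many relations. A \emph{literal} is a Boolean variable or its negation.

\begin{lemma}[Direct powers]\label{lem:boolean}
Let $Z=\{0,1\}^r$ with $r\ge1$, and let $\mathcal B$ be the set of Boolean functions on $Z$ that depend on at most three variables. Let $H$ be the group with generators $S_b$, for $b\in\mathcal B$, in which every triple $(S_b,S_{b'},S_{b''})$ has the Boolean type of $(\delta_b,\delta_{b'},\delta_{b''})$. Then $S_b\mapsto\delta_b$ defines an isomorphism $H\to S^Z$.
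\end{lemma}

\begin{proof}
The map is well defined and surjective. The relations put $S_{b\wedge b'}$ and $S_{b\vee b'}$ in $\langle S_b,S_{b'}\rangle$ whenever these functions lie in $\mathcal B$. So $H$ is generated by the $S_\ell$ for literals $\ell$.

For a literal $x$, let $H_x$ be generated by the $S_{x\wedge\ell}$ for all literals $\ell$. The relations say that $H_x$ and $H_{\neg x}$ commute, and that $S_\ell(s)=S_{x\wedge\ell}(s)S_{\neg x\wedge\ell}(s)$. Thus $H=H_xH_{\neg x}$. Since $H$ is perfect, $\overline H=H/Z(H)$ has trivial center by Gr\"un's lemma. Hence $\overline H=\overline H_x\times\overline H_{\neg x}$. Let $\rho_x$ be the projection onto $\overline H_x$.

These projections commute with each other. Indeed, suppose a centerless group decomposes as $H_1\times H_2$ and also as $H_3\times H_4$. If an element centralizes $H_2$, then so do its components in $H_3$ and $H_4$. The centralizer of $H_2$ is $H_1$, so $H_1=(H_1\cap H_3)\times(H_1\cap H_4)$, and likewise for $H_2$.

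For $z\in Z$ let $\rho_z$ be the composite of the $\rho_x$ over the literals true at $z$. Then $\overline H$ is the direct product of the groups $\rho_z(\overline H)$. If $\ell$ is false at $z$ then $\rho_zS_\ell$ is trivial, since $S_\ell(S)\le H_\ell$. If $\ell$ is true at $z$, it follows from $S_1(s)=S_\ell(s)S_{\neg\ell}(s)$ that $\rho_zS_\ell=\rho_zS_1$, where $1$ is the constant function. So $\rho_z(\overline H)$ is a quotient of $S$, and $|\overline H|\le|S^Z|$.

The surjection $H\to S^Z$ factors through $\overline H$, so its kernel is $Z(H)$. Thus $H$ is a perfect central extension of the superperfect group $S^Z$, and the kernel is trivial.
\end{proof}

\section{Two presentations of wreath products}\label{sec:two}

\subsection{Spreading the generators out}

The first construction makes the presentation larger, in exchange for control over all subgroups generated by few generators.

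\begin{proposition}\label{prop:spread}
There is an algorithm that takes a system $P$ with exactly one $*$-tuple and an integer $t\ge1$, runs in time polynomial in $t$ and the size of $P$, and outputs a system $P'=\Phi(P,t)$ with exactly one $*$-tuple, such that
\[
G(P')\cong(A\times D)\wr_VG(P).
\]
Here $A$ is a finite group containing $B$, the set $V$ is finite, and $D$ acts trivially on $V$. Moreover, the following hold.
\begin{enumerate}[label=(\alph*)]
\item Each element of $\Sigma(P')$ has at most two non-trivial states, and these lie in $\Sigma(P)$.
\item Any $t$ generators of $P'$ lie in a subgroup of the form $(A'\times D)\ltimes\prod_{v\in V}C_v$, where $A'\le A$ and each $C_v$ is trivial or a cell group of $P$.
\item There are distinct points $v_y\in V$, for $y\in Y$, with $bv_y=v_{by}$ for $b\in B$, and
\[
\pi_{P'}(w)=\bar w\prod_{y\in Y}\pi_P(w_y)^{(v_y)}\quad\text{for all }w\in B*F.
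\]
\item Every generator outside the $*$-tuple is trivial or projects injectively to $D$. For each $\tau\ne*$, some $\tau$-tuple induces the inclusion $T_\tau\to D$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: a presentation of $A\wr_VG(P)$.} Let $I$ be the index set of $P$ and let $L=5t+1$. Consider the vector space over $\Ftwo$ with a coordinate $0$, coordinates $1,\dots,d$, and a \emph{block} of $L$ coordinates for each $i\in I$. Let $V$ be the set of non-zero vectors and $A$ the special linear group, with $B$ acting on the coordinates $1,\dots,d$. The \emph{support} of a vector is the set of $i\in I$ whose block is non-zero. Let $U_i$ be the set of $v\in V$ such that
\begin{itemize}
\item $v_0=1$, and every block has the form $(1,\dots,1,0,\dots,0)$,
\item block $i$ consists entirely of ones, and
\item the support of $v$ is contained in a cell of $P$.
\end{itemize}
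The coordinates $1,\dots,d$ are unconstrained. Cells have at most $k$ elements, so $U_i$ has polynomial size. For a tuple $\bi$ of $P$, let $v_\bi$ have ones in coordinate $0$ and in the blocks of the entries of $\bi$, and zeros elsewhere.

Form a system with a generator $Q_\alpha$ for each set $\alpha$ of five coordinates, a generator $S_{i,v}$ for each $i\in I$ and $v\in U_i$, and the following relations.
\begin{enumerate}[label=(A\arabic*)]
\item For each set $\beta$ of six coordinates, $(Q_\alpha)_{\alpha\subset\beta}$ has type (T2).
\item $S_{i,v}$ and $S_{j,v'}$ commute whenever $v\ne v'$.
\item For each $\tau$-tuple $\bi$ of $P$, the tuple $(S_{i_p,v_\bi})_p$ has type $\tau$. For $\tau=*$ we write this as two relations, one of type $B$ and one of type $F$.
\item Let $\beta$ be a set of six coordinates containing $0$, and let $v,v'\in U_i$ agree outside $\beta$. Then $((Q_\alpha)_{\alpha\subset\beta},S_{i,v},S_{i,v'})$ has type (T3), where the last two marks are the copies of $S$ at $v|_\beta$ and $v'|_\beta$.
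\end{enumerate}
These relations hold in $A\wr_VG(P)$, with $S_{i,v}=S_i^{(v)}$. We use Lemma~\ref{lem:wreath} to construct the inverse map to the group $H$ of this system.

By (A1), the element of $H$ representing an elementary matrix does not depend on which $Q_\alpha$ it is taken from. Each Steinberg relation involves at most four coordinates, so Citation~\ref{cit:steinberg} gives a homomorphism $A\to H$. Condition (2) of Lemma~\ref{lem:wreath} follows from (A2), since $A$ is $2$-transitive on $V$ and $|U_i|\ge2$. Condition (3) is (A3).

For condition (1), any two points of $U_i$ are joined by a path in $U_i$ that changes one coordinate at a time. By (A4), each step is realized by an element of some $\SL_\beta$ that conjugates the generators correctly. Also, by (A4) with $v=v'$, the stabilizer of $v$ in $\SL_\beta$ centralizes $S_{i,v}$. It remains to see that these stabilizers generate the stabilizer of $v$ in $A$.

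Write $e_a$ for the basis vectors and $x_a$ for the coordinate functionals. The stabilizer of $e_0$ is generated by the transvections $u\mapsto u+x_c(u)e_a$ with $c\ne0$ and $a\ne c$. Conjugate by the map sending $e_0$ to $v$ and fixing the other basis vectors, and put $\lambda_c=x_c+v_cx_0$. We find that the stabilizer of $v$ is generated by the maps $u\mapsto u+\lambda_c(u)e_a$ with $a\ne0,c$ and the maps $u\mapsto u+\lambda_c(u)v$. The former involve only the coordinates $0,a,c$. For the latter, write
\[
v=(e_0+v_ce_c)+\sum_{a\ne0,c}v_ae_a.
\]
Each summand lies in $\ker\lambda_c$, so the map is a product of transvections that fix $v$ and involve only $0$ and at most two other coordinates. This proves (1). The two homomorphisms are mutually inverse on generators, so $H\cong A\wr_VG(P)$.

\emph{Step 2: the new marks.} Let $\bi$ be the $*$-tuple of $P$, and let $v_y$ be $v_\bi$ with $y$ placed in the coordinates $1,\dots,d$. The formula in (c) defines a homomorphism $\pi'\colon B*F\to A\wr_VG(P)$. Composing a mark of $B$ with $\pi'$ gives one of the generators $Q_\alpha$. Composing a mark of $F$ with $\pi'$ gives the pointwise product of two commuting generators. One of these is some $S_{i_p,v_o}$, and the other is either some $S_{i_{p'},v_y}$ with $y\ne o$ or some $Q_\alpha$ in $B_0$. Adjoin each such product as a new generator, defined by a Boolean relation. Call the resulting system $P^1$. Its group is still $A\wr_VG(P)$, and it has no $*$-tuples.

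\emph{Step 3: making the generators visible.} Form a system $P^2$ with the generators of $P^1$ and one more generator $S_z$. For each old index $i$, require $(S_i,S_z)$ to have the Boolean type given by the diagonal and the second factor of $S\times S$. This says that $S_i(s)=g_i(s)S_z(s)$, for a homomorphism $g_i$ whose image commutes with $S_z$. Replace each $\tau$-tuple $\bi$ with $\tau\in\types_0$ by the $\tau^+$-tuple $(\bi,z)$, and leave the $\tau^+$-tuples unchanged.

Each of these relations is equivalent to the original relation on the $g_i$. For $\tau\in\types_0$ this is the definition of $\tau^+$. For a type $\tau^+$, the constant tuple $(S_z,\dots,S_z)$ has that type, by projecting $T_\tau\times S$ to $S$. So each relator of the type takes the same value on the $S_i$ as on the $g_i$. Hence $G(P^2)\cong G(P^1)\times S$, and every generator projects isomorphically to the factor $S$.

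For each $i$ representing a mark of $\pi'$, adjoin $g_i$ as a new generator using a Boolean relation. Declare these to be the $*$-tuple; this relation already holds. Finally, for each $\tau\ne*$ adjoin a $\tau$-tuple of new generators that commute with all generators outside that tuple. The result is $P'$. Its group is $(A\wr_VG(P))\times D$, and (a), (c) and (d) hold by construction.

\emph{Step 4: proof of (b).} The image in $A$ of each generator lies in a single $Q_\alpha$. So for $t$ given generators, these images lie in the special linear group $A'$ of a set of at most $5t$ coordinates. Two vectors in the same $A'$-orbit differ in fewer than $L$ coordinates.

If one of the given generators has a non-trivial state at $v$, that state lies in some $S_i$ with $v\in U_i$. Fix such a $v$, and a cell $\sigma$ containing its support. Suppose one of the generators has a non-trivial state in $S_j$ at a point $v'\in U_j$ of the same orbit. Block $j$ of $v'$ consists of $L$ ones, so block $j$ of $v$ is non-zero, and $j\in\sigma$. We can therefore use the cell group of $\sigma$ at every point of this orbit. On orbits with no non-trivial states we use the trivial group.
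\end{proof}

\subsection{Packing the generators together}

The second construction makes the presentation much smaller, provided it is described by a short program. For a deterministic Turing machine $M$ and $m\ge1$, let $P(M,m)$ be the system on $\{0,1\}^m$ whose $\tau$-tuples are those $\bi$ such that $M$ accepts $(1^m,\tau,\bi)$ within $2^m$ steps.

\begin{proposition}\label{prop:pack}
There is an algorithm that takes $M$ and $m$, runs in time polynomial in $|M|+m$, and outputs a system $\Psi(M,m)$ with exactly one $*$-tuple, such that
\[
G(\Psi(M,m))\cong W\wr_\Omega G',\qquad\text{where }G'=G(P(M,m)).
\]
Here $\log|\Omega|$ is bounded by a polynomial in $|M|+m$. Moreover, the following hold.
\begin{enumerate}[label=(\alph*)]
\item Each generator of $\Psi(M,m)$ is a mark of one of the factors $W_0$ of $W$, or lies in $(G')^\Omega$. For each $\omega$ there are at most $k$ generators of $P(M,m)$ whose union contains the state at $\omega$ of every element of $\Sigma(\Psi(M,m))$.
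\item For each $\tau\in\types$ there is a \emph{principal} $\tau$-tuple, whose induced homomorphism maps $T_\tau$ into $(G')^\Omega$. Every homomorphism $T_\tau\to G'$ induced by a $\tau$-tuple of $P(M,m)$ occurs among its coordinates. For $\tau=*$ the remaining coordinates are trivial.
\item Suppose $g$ lies in the group of a cell that does not come from a principal tuple, and $\bar g=1$. Then every state of $g$ lies in $\Sigma(P(M,m))$.
\end{enumerate}
\end{proposition}

\begin{proof}
In this proof, ``polynomial'' means polynomial in $|M|+m$.

\emph{Step 1: moving the computation into the presentation.} The first $2^m$ steps of $M$ on the input $(1^m,\tau,\bi)$ are simulated by the usual tableau circuit; see \cite[Chapters~8 and~20]{papa94}. We build it from constant gates and NAND gates, so that its output has value $1$ exactly when $\bi$ is a $\tau$-tuple. The gates have names of polynomial length, and the kind and predecessors of a gate can be computed from its name and the input in polynomial time.

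Define a system $P''$ as follows. It has the generators $S_i$ for $i\in\{0,1\}^m$. It also has a generator $S(\tau,\bi,p,\gamma)$ for each $\tau$, each tuple $\bi$ of the arity of $\tau$, each position $p$ in $\bi$, and each gate $\gamma$ of the corresponding circuit. Fix $\tau,\bi,p$ and abbreviate this generator to $S_\gamma$.
\begin{itemize}
\item If $\gamma$ is the constant $0$, require $S_\gamma$ to be trivial. If it is the constant $1$, require $S_\gamma=S_{i_p}$.
\item If $\gamma$ is the NAND of $\gamma'$ and $\gamma''$, require $(S_{i_p},S_{\gamma'},S_{\gamma''},S_\gamma)$ to have the type of $(\delta_1,\delta_x,\delta_y,\delta_{\neg(x\wedge y)})$ in $S^{\{0,1\}^2}$.
\end{itemize}
Finally, for each $\tau$ and $\bi$, require $(S(\tau,\bi,p,\mathrm{output}))_p$ to have type $\tau$.

Suppose each of $S_{\gamma'}$ and $S_{\gamma''}$ is trivial or equal to $S_{i_p}$. The homomorphism induced by the NAND relation then kills $\delta_x$ or $\delta_{\neg x}$, and kills $\delta_y$ or $\delta_{\neg y}$. So it factors through the projection to the corresponding coordinate of $S^{\{0,1\}^2}$. By induction, the gate relations say exactly that $S_\gamma$ is trivial if $\gamma$ has value $0$, and equals $S_{i_p}$ if $\gamma$ has value $1$. The final relation is then the relation $\tau$ on $\bi$ if $\bi$ is a $\tau$-tuple, and is vacuous otherwise. Thus $G(P'')=G'$, and each generator of $P''$ is trivial or is a generator of $P(M,m)$.

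Encode the generators of $P''$ by binary strings of length $30q$, with $q$ polynomial, and declare unused strings to be trivial generators. Using a basis of $\Lambda$, we identify the index set of $P''$ with $I=\Lambda/2^q\Lambda$. The $\tau$-tuples of $P''$ can be recognized in polynomial time, so in polynomial time we can construct Boolean circuits that recognize them.

\emph{Step 2: the system $\Psi(M,m)$.} Let $W=W_0^k$ act on $\Omega=I^k$ factorwise, and write $\omega=(\omega_1,\dots,\omega_k)$. Call the $30qk$ bits of $\omega$ the \emph{input variables}. Construct one circuit on these variables, with gates of fan-in at most two, that computes all of the following:
\begin{itemize}
\item for each $\tau$ of arity $j$, the function $c_\tau$ saying that $(\omega_1,\dots,\omega_j)$ is a $\tau$-tuple of $P''$;
\item for $p\ne p'$, the function $e_{pp'}$ saying that $\omega_p=\omega_{p'}$;
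\item the function $\ell\circ Q(g)^{-1}$, for each input literal $\ell$, each mark $Q$ of a factor of $W$, and each $g\in S$.
\end{itemize}
This takes polynomial time, since the $Q(g)$ act by fixed affine maps modulo $2^q$. Introduce a further variable for each gate, and let $\mathcal B$ be the set of Boolean functions depending on at most three of all these variables. The assignments in which every gate is computed correctly form a copy of $\Omega$, so each $b\in\mathcal B$ determines a subset of $\Omega$.

The generators of $\Psi(M,m)$ are the marks of the $k$ factors of $W$, together with $S_{p,b}$ for $1\le p\le k$ and $b\in\mathcal B$. The relations are as follows.
\begin{enumerate}[label=(B\arabic*)]
\item The marks of each factor have type (T5), and marks of different factors commute.
\item For each $p$, the $S_{p,b}$ satisfy the relations of Lemma~\ref{lem:boolean}. Also $S_{p,b}$ is trivial when $b$ says that a given gate is computed incorrectly.
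\item $S_{p,x\wedge\ell}$ and $S_{p',\neg x\wedge\ell'}$ commute, for all $p,p'$ and all input literals $x,\ell,\ell'$.
\item For each $\tau$ of arity $j$, the tuple $(S_{1,c_\tau},\dots,S_{j,c_\tau})$ has type $\tau$. These are the principal tuples.
\item $S_{p,e_{pp'}}=S_{p',e_{pp'}}$ for $p\ne p'$.
\item Let $Q$ be a mark of a factor other than the $p$th, let $g\in S$, and let $\ell$ be an input literal. Then $(Q,S_{p,\ell},S_{p,\ell\circ Q(g)^{-1}})$ has the type (T4) corresponding to $g$.
\end{enumerate}
This system can be written down in polynomial time. Let $H$ be its group.

\emph{Step 3: the map to the wreath product.} Send the marks to $W$, and let
\begin{equation}\label{eq:pack}
S_{p,b}(s)\longmapsto\prod_{\omega\in\Omega,\ b(\omega)=1}S_{\omega_p}(s)^{(\omega)}.
\end{equation}
Relation (B1) is clear, and (B2)--(B5) hold in each coordinate. For (B6), put $y(\omega)=\{h\in S\mid \ell(Q(h)^{-1}\omega)=1\}$, so that $y(Q(h)\omega)=h\,y(\omega)$. Map $(s_y)_{y\in\mathcal Y}\in S^{\mathcal Y}$ to the element whose state at $\omega$ is $S_{\omega_p}(s_{y(\omega)})$, or is trivial if $y(\omega)$ is empty. Since $Q$ does not change $\omega_p$, this is equivariant. So it extends to $S\wr_{\mathcal Y}S$, and it sends the marks to the required tuple. We obtain a homomorphism $H\to W\wr_\Omega G'$.

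\emph{Step 4: the inverse map.} By (B1) we have a homomorphism $W\to H$. By (B2) and Lemma~\ref{lem:boolean}, for each $p$ we have a homomorphism $S^\Omega\to H$ taking $\delta_b$ to $S_{p,b}$. Let $s_{p,\omega}\colon S\to H$ be its restriction to the coordinate $\omega$.

If $\omega\ne\omega'$, choose an input literal $x$ that is true at $\omega$ and false at $\omega'$. Then $s_{p,\omega}$ lands in the subgroup generated by the $S_{p,x\wedge\ell}$, and $s_{p',\omega'}$ lands in the subgroup generated by the $S_{p',\neg x\wedge\ell'}$. By (B3), the groups $H_\omega=\langle s_{1,\omega},\dots,s_{k,\omega}\rangle$ therefore commute pairwise.

Let $R$ be a relator of a type $\tau$, that is, an element of the kernel of $S*\dots*S\to T_\tau$. By (B4),
\[
\prod_{c_\tau(\omega)=1}R(s_{1,\omega},\dots,s_{j,\omega})=1.
\]
Each factor is the inverse of the product of the others, so it is central in $H_\omega$. By Lemma~\ref{lem:central}, $(s_{1,\omega},\dots,s_{j,\omega})$ has type $\tau$ whenever $c_\tau(\omega)=1$. The same argument applied to (B5) shows that $s_{p,\omega}=s_{p',\omega}$ whenever $\omega_p=\omega_{p'}$.

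By (B6), $Q(g)$ conjugates $S_{p,\ell}$ to $S_{p,\ell\circ Q(g)^{-1}}$. The $\delta_\ell$ generate $S^\Omega$, so
\begin{equation}\label{eq:transport}
ws_{p,\omega}w^{-1}=s_{p,w\omega}\quad\text{for all $w\in W$ with trivial $p$th component.}
\end{equation}

Now let $U_i=\{\omega\mid\omega_p=i\text{ for some }p\}$, and set $f_{i,\omega}=s_{p,\omega}$ for any such $p$. We check the conditions of Lemma~\ref{lem:wreath}, with base point $(i,\dots,i)\in U_i$. The stabilizer of this point is the product of its stabilizers in the $k$ factors. Each of these centralizes $f_{i,(i,\dots,i)}$, by \eqref{eq:transport} with $p$ chosen to be a different factor. The rest of (1) also follows from \eqref{eq:transport}. For (2), given $(\omega,\omega')$, use the first factor to move $\omega_1$ to $i$ and the second to move $\omega_2'$ to $j$. The commutation in (2), and condition (3), were proved above. We obtain a homomorphism $W\wr_\Omega G'\to H$, and the two maps are mutually inverse on generators.

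Statements (a) and (b) can be read off from \eqref{eq:pack} and Step 1. For (c), let $D_p$ be the image of the $p$th copy of $S^\Omega$. All states of elements of $D_p$ lie in $\Sigma(P(M,m))$. The cell groups from (B1) lie in $W$, those from (B2) and (B5) lie in some $D_p$, and those from (B6) lie in some $Q(S)\ltimes D_p$. Those from (B3) are products of two generators with disjoint supports in $\Omega$. Singletons lie in $W$ or in some $D_p$. In each case (c) follows.
\end{proof}

\section{Proof of the main result}\label{sec:proof}

We first arrange for the two constructions to feed into each other. Put $t(m)=2^{\lceil\sqrt m\,\rceil}$.

By Kleene's recursion theorem \cite[Section~6.1]{sipser}, there is a Turing machine $M$ that behaves as follows on an input $(1^m,\tau,\bi)$. It obtains its own description and computes the system
\[
\Phi\big(\Psi(M,t(m)),\,t(m)\big).
\]
It numbers the generators of this system by distinct strings in $\{0,1\}^m$, rejecting if there are too many, and declares the unused strings to be trivial generators. It then accepts if and only if $\bi$ is a $\tau$-tuple of the result. There is no circularity here, since computing $\Psi(M,t(m))$ uses only the description of $M$ and does not run $M$.

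By Propositions~\ref{prop:spread} and~\ref{prop:pack}, the running time and the number of generators are polynomial in $t(m)$. So both are at most $2^m$ for all $m\ge m_0$, say, and we may assume also that $t(m)>m$ for these $m$. Set
\[
m_{n+1}=t_n=t(m_n),\qquad P_n=\Psi(M,m_n),\qquad P_n'=P(M,m_n).
\]
Then $P_n'$ is $\Phi(P_{n+1},t_n)$ with some trivial generators added. Writing $G_n=G(P_n)$ and $G_n'=G(P_n')$, we have
\begin{equation}\label{eq:tower}
G_n\cong W\wr_{\Omega_n}G_n'\quad\text{and}\quad G_n'\cong(A_n\times D)\wr_{V_n}G_{n+1}
\end{equation}
for all $n\ge0$. Write $\pi_n$ and $\pi_n'$ for the homomorphisms from $B*F$ to $G_n$ and $G_n'$ induced by the $*$-tuples.

\begin{lemma}[The mother group]\label{lem:marked}
The homomorphisms $\pi_n$ and $\pi_n'$ have kernel $K$, and their images meet $N(G_n)$ and $N(G_n')$ trivially.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:pack}(b), $\pi_n(w)$ lies in $(G_n')^{\Omega_n}$, each of its states is trivial or equal to $\pi_n'(w)$, and at least one equals $\pi_n'(w)$. By Proposition~\ref{prop:spread}(c), $\pi_n'(w)$ has image $\bar w$ in $A_n\times D$, and its states are the $\pi_{n+1}(w_y)$ and otherwise trivial.

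By Lemma~\ref{lem:residual}, $\pi_n(w)\in N(G_n)$ implies $\pi_n'(w)\in N(G_n')$. This in turn implies that $\bar w=1$ and $\pi_{n+1}(w_y)\in N(G_{n+1})$ for all $y$. Iterating, either hypothesis shows that $w$ acts trivially on every level of $Y^*$, so $w\in K$.

Conversely, suppose $w\in K$. Then $w$ and all its iterated states act trivially on $Y$, and by Proposition~\ref{prop:mother}(3) the states at some level are trivial in $B*F$. Working back up from that level gives $\pi_n'(w)=1$ and $\pi_n(w)=1$.
\end{proof}

\begin{lemma}[Cell groups]\label{lem:cells}
Every cell group of $P_n$ is amenable and meets $N(G_n)$ trivially.
\end{lemma}

\begin{proof}
The cell group of the $*$-tuple is isomorphic to $\Mo_d$, and is covered by Lemma~\ref{lem:marked} and Proposition~\ref{prop:mother}(1). Every other cell group is a quotient of $S$ or of some $T_\tau$ with $\tau\ne*$, so it is amenable.

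Consider the principal $\tau$-tuple for some $\tau\ne*$. By Propositions~\ref{prop:pack}(b) and~\ref{prop:spread}(d), one coordinate of its induced homomorphism is the inclusion $T_\tau\to D\le G_n'$. By Lemma~\ref{lem:residual} we have $D\cap N(G_n')=1$, and hence this cell group meets $N(G_n)$ trivially.

Finally, let $g\in N(G_n)$ lie in any other cell group. By Lemma~\ref{lem:residual} and Proposition~\ref{prop:pack}(c), we have $\bar g=1$ and each state of $g$ lies in $N(G_n')\cap\Sigma(P_n')$. Every generator of $P_n'$ meets $N(G_n')$ trivially. For those in the $*$-tuple this is Lemma~\ref{lem:marked}, and for the others it follows from Proposition~\ref{prop:spread}(d). So $g=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thrm:main}]
Let $\Gamma$ be a finitely generated group of bounded automatic automorphisms. By Citation~\ref{cit:bkn} and Proposition~\ref{prop:mother}(2), we can choose $d\ge6$ such that $\Gamma$ embeds in $B\wr_Y\Mo_d$. Carry out the construction above for this $d$. The group $G_0=G(P_0)$ is finitely presented. By Lemma~\ref{lem:marked}, Proposition~\ref{prop:spread}(c) and \eqref{eq:tower}, we have embeddings
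\[
\Gamma\hookrightarrow B\wr_Y\Mo_d\hookrightarrow B\wr_YG_1\hookrightarrow G_0'\hookrightarrow G_0.
\]
It remains to prove that $G_0$ is residually finite and amenable.

\emph{Residual finiteness.} Let $g\in N(G_0)$ be a product of $\lambda$ elements of $\Sigma(P_0)$, and choose $n$ with $t_n\ge\lambda$. Decompose $g$ repeatedly using \eqref{eq:tower}. By Lemma~\ref{lem:residual}, at each stage the image in the acting group is trivial, and the states lie in $N(G_j')$ or $N(G_{j+1})$ respectively. By part (a) of Propositions~\ref{prop:spread} and~\ref{prop:pack}, passing to a state does not increase word length. So each iterated state of $g$ in $G_n'$ lies in a subgroup generated by at most $t_n$ generators of $P_n'$. By Proposition~\ref{prop:spread}(b), each iterated state of $g$ in $G_{n+1}$ lies in a cell group of $P_{n+1}$. It also lies in $N(G_{n+1})$, so it is trivial by Lemma~\ref{lem:cells}. Hence $g=1$.

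\emph{Amenability.} Put $\varphi_n=\varphi(\Sigma(P_n))$. Applying Lemma~\ref{lem:folner}(1) to the two wreath products in \eqref{eq:tower} gives
\begin{equation}\label{eq:up}
\varphi_n\le2\,|\Omega_n|\,\varphi_{n+1}.
\end{equation}
We now bound $\varphi_n$ directly. Consider balls in $W$ with respect to the union of the images of its marks. Since $W$ is virtually nilpotent, there is $c\ge1$ such that the ball of radius $r$ has at most $r^c$ elements for all $r\ge2$. Let $\varepsilon=t_n^{-1/(3c)}$ and $R=\lceil\varepsilon^{-2}\rceil$. For large $n$ we have $(1+\varepsilon)^R>R^c$. So there is a ball $E$ of radius less than $R$ such that the next ball has at most $(1+\varepsilon)|E|$ elements. Then $|\bar gE\setminus E|\le\varepsilon|E|$ for all $g\in\Sigma(P_n)$, and for large $n$,
\[
k|E|\le kR^c\le k\,2^c\,t_n^{2/3}\le t_n.
\]
Fix $\omega\in\Omega_n$. By Proposition~\ref{prop:pack}(a), the states $g_{w\omega}$, for $g\in\Sigma(P_n)$ and $w\in E$, lie in a union of at most $k|E|\le t_n$ generators of $P_n'$. These generate an amenable group, by Proposition~\ref{prop:spread}(b) and Lemma~\ref{lem:cells}. Lemma~\ref{lem:folner}(2) now gives
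\[
\varphi_n\le t_n^{-1/(3c)}\le2^{-\sqrt{m_n}/(3c)}
\]
for all large $n$.

By Proposition~\ref{prop:pack}, there is a constant $c'$ with $2|\Omega_j|\le2^{m_j^{c'}}$ for all $j$. Combining the last bound with \eqref{eq:up}, we get
\[
\varphi_0\le2^{\,n\,m_{n-1}^{c'}-\sqrt{m_n}/(3c)}
\]
for all large $n$. Since $n\le m_{n-1}$ and $m_n\ge2^{\sqrt{m_{n-1}}}$, the exponent tends to $-\infty$. Hence $\varphi_0=0$, and $G_0$ is amenable.
\end{proof}

\section{Examples}\label{sec:examples}

\begin{example}
The Grigorchuk group, the Gupta--Sidki groups, the Fabrykowski--Gupta group and the Basilica group are generated by bounded automata. So is the iterated monodromy group of any post-critically finite polynomial; see \cite{bkn10}. By Theorem~\ref{thrm:main}, each of them embeds in a finitely presented, residually finite, amenable group.
\end{example}

Recall that the \emph{subexponentially amenable} groups are those built from groups of subexponential growth by taking subgroups, quotients, extensions and directed unions. Every elementary amenable group is subexponentially amenable.

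\begin{proof}[Proof of Theorem~\ref{thrm:day}]
The Grigorchuk group and the Basilica group both consist of bounded automatic automorphisms of the binary tree. Apply Theorem~\ref{thrm:main} to the group they generate together. The resulting group contains the Grigorchuk group, which is an infinite finitely generated torsion group of intermediate growth \cite{grig80,grig84}. It also contains the Basilica group, which is not subexponentially amenable \cite{gz02}. So it is not subexponentially amenable, and in particular it is not elementary amenable.
\end{proof}

The group $G_0$ is not itself self-similar. It contains the groups $A_n$, hence every finite group, so it cannot act faithfully on a regular rooted tree. It also surjects onto the infinite virtually nilpotent group $W$, so it is not a torsion group. Our proof of amenability uses both the growth of the parameters $t_n$ and the polynomial growth of $W$, and we do not know the answers to the following.

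\begin{question}
Is there a finitely presented self-similar group that is amenable but not elementary amenable? Is there an infinite finitely presented amenable torsion group?
\end{question}

\end{document}
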